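\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thmA}{Theorem}\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{problem*}{Problem}
\theoremstyle{definition}
\newtheorem*{ex*}{Example}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\MacP}{MacP}
\DeclareMathOperator{\sign}{sign}
\newcommand{\GP}{\widetilde{\Fl}}
\newcommand{\br}{\mathbf r}
\newcommand{\bM}{\mathbf M}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\T}{\mathbb T}
\renewcommand{\S}{\mathbb S}
\newcommand{\RP}{\mathbb{RP}}

\title{The MacPhersonian conjecture for complete flags}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Over any perfect tract $F$, we show that the weak order on flag $F$-matroids of rank $(1,2,\dots,r)$ on a countable ground set is a classifying space for $(F^\times)^r$. For the sign hyperfield, this proves the analogue of the infinite MacPhersonian conjecture for such flags, for every $r$. We prove a sharp stability theorem for flag matroids over arbitrary tracts, answer a question of Jarra and Lorscheid on the mod $2$ cohomology of oriented flag varieties, and show that the combinatorial flag variety of the symmetric group is shellable. The conjecture for Grassmannians of rank at least $4$ is not settled here.
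\end{abstract}

\maketitle

\section*{Introduction}

The MacPhersonian $\MacP(r,n)$ is the poset of oriented matroids of rank $r$ on $n$ elements, ordered by weak maps. The MacPhersonian conjecture \cite{MZ} asks whether it has the homotopy type of the real Grassmannian. For $n=\infty$, it asks whether matroid bundles and real vector bundles have the same classification. A proof by Biss \cite{Biss} was retracted.

The published positive results that we know of stop at rank $3$. Babson \cite{Babson} treats rank at most $2$ and flags of rank $(1,2)$, see also \cite{Abawonse}, and Dobbins \cite{Dobbins} treats rank $3$. In arbitrary rank, Anderson \cite{Anderson} proves that the homotopy groups stabilize in $n$, and Anderson and Davis \cite{AD} prove that the comparison map is surjective on mod $2$ cohomology.

Jarra and Lorscheid \cite{JL} define flag matroids over any tract and construct their moduli space. Its points over the sign hyperfield $\S$ form a flag version of the MacPhersonian, and they ask how its topology compares with that of the real flag manifold.

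\subsection*{Summary of results}
We determine the homotopy type of this space for flags of rank $(1,2,\dots,r)$ on an infinite ground set. We call these flags \emph{complete}. To our knowledge, this is the first case of the conjecture to be established in unbounded rank. We also obtain results for flags of arbitrary rank, and a Solomon--Tits theorem for ordinary matroids.

\subsection*{Oriented flag varieties}
Let $\Fl(\br,n)(F)$ be the set of flag $F$-matroids of rank $\br=(r_1,\dots,r_s)$ on $[n]=\{1,\dots,n\}$, partially ordered by weak maps. Let $\Fl(\br,\infty)(F)$ be the union of these posets under the addition of loops, and write $\|P\|$ for the order complex of a poset $P$. We give $\Fl(\br,n)(\S)$ the topology whose open sets are the upper sets, and the flag manifold $\Fl(\br,n)(\R)$ its usual topology.

\begin{thmA}\label{A}
Let $\br=(1,2,\dots,r)$ and $n>r$. The map
\[
 \sign:\ \Fl(\br,n)(\R)\longrightarrow\Fl(\br,n)(\S)
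\]
induces isomorphisms on $\pi_i$ for all $i<n-r$. In the limit $n\to\infty$, it induces isomorphisms on all homotopy groups, and
\[
 \|\Fl(\br,\infty)(\S)\|\ \simeq\ (\RP^\infty)^r.
\]
\end{thmA}

Thus every family of complete oriented flag matroids over a finite complex is homotopic, after adding loops, to a family that comes from $r$ real line bundles. These line bundles are unique up to isomorphism.

There is no restriction on the oriented matroids involved. Every oriented matroid is the top constituent of a complete flag, obtained by contracting the elements of a basis one at a time. Moreover, for finite $n$, the fibres of the map that forgets the top constituent are spaces of liftings. These are dual to extension spaces and can be disconnected \cite{MR,Liu}.

\subsection*{Other tracts}
Theorem \ref{A} follows from two results that hold well beyond $\S$. The first applies to perfect tracts, which include fields, partial fields, $\K$, $\S$ and $\T$.

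\begin{thmA}\label{B}
Let $F$ be a perfect tract and $\br^+=(r_1,\dots,r_s,r_s+1)$. Then
\[
 \|\Fl(\br^+,\infty)(F)\|\ \simeq\ \|\Fl(\br,\infty)(F)\|\times BF^\times,
\]
where $F^\times$ is discrete. For $\br=(1,\dots,r)$, the space $\|\Fl(\br,\infty)(F)\|$ is an Eilenberg--MacLane space $K\big((F^\times)^r,1\big)$.
\end{thmA}

\begin{ex*}[Consecutive ranks]
For $\br=(k,k+1,\dots,r)$, we obtain
\[
 \|\Fl(\br,\infty)(\S)\|\ \simeq\ \|\MacP(k,\infty)\|\times(\RP^\infty)^{r-k}.
\]
By \cite{Babson,Dobbins}, this is the homotopy type of the real flag variety whenever $k\leq3$.
\end{ex*}

\begin{thmA}\label{C}
For every tract $F$, every $\br$ and every $n\geq r_s$, the inclusion
\[
 \|\Fl(\br,n)(F)\|\longrightarrow\|\Fl(\br,n+1)(F)\|
\]
is $(n-r_s)$-connected.
\end{thmA}

The case $F=\S$ and $\br=(1)$, which is $\RP^{n-1}\subset\RP^n$, shows that the bound is sharp. For MacPhersonians, the range in \cite{Anderson} requires $n$ to grow like the product of the rank and the degree.

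\subsection*{Characteristic classes}
Jarra and Lorscheid ask whether the sign map is surjective on mod $2$ cohomology. Surjectivity follows quickly from \cite{AD}. We show that the whole cohomology ring lifts.

\begin{thmA}\label{D}
For all $\br$ and $n\geq r_s$, the map
\[
 \sign^*:\ H^*\big(\Fl(\br,n)(\S);\F_2\big)\longrightarrow H^*\big(\Fl(\br,n)(\R);\F_2\big)
\]
has a section that is a homomorphism of graded rings.
\end{thmA}

\subsection*{Relation to Tits geometries}
Let $\Omega_n$ be the order complex of the matroids of ranks $1,\dots,n-1$ on $[n]$, ordered by quotients. Borovik, Gelfand and White \cite{BGW} propose this \emph{combinatorial flag variety} as a building over the field with one element. The underlying poset is not semimodular for $n\geq8$ \cite{Wang}. It nevertheless satisfies the Solomon--Tits theorem.

\begin{thmA}\label{E}
For $n\geq2$, the complex $\Omega_n$ is shellable, and hence Cohen--Macaulay. It is homotopy equivalent to a wedge of spheres of dimension $n-2$. The spheres are indexed by the flag matroids $(M_0,\dots,M_n)$ of rank $(0,\dots,n)$ in which no $M_i$ with $0<i<n$ is the Higgs lift of $M_{i-1}$ towards $M_{i+1}$.
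\end{thmA}

The closest earlier result is the shellability of the subposet of lattice path matroids \cite{BDKL}. The analogue for valuated matroids fails, since the corresponding complex is not even pure \cite{Eur}.

\subsection*{What is not proved}
The case of greatest interest is $\MacP(r,\infty)$ for $r\geq4$, and we were not able to decide it. The proof of Theorem \ref{B} uses that a quotient of corank $1$ is a pair of minors of a single matroid. In corank $2$, this is false over $\S$ \cite{RG,Wu} and over $\T$ \cite{Eur}. What is missing is a version of this factorization up to homotopy.

\begin{problem*}
Is the direct sum map
\[
 \|\MacP(k,\infty)\|\times\|\MacP(l,\infty)\|\longrightarrow\|\Fl((k,k+l),\infty)(\S)\|
\]
a homotopy equivalence when $l\geq2$?
\end{problem*}

\section{Flag matroids and the weak order}

\subsection{Flag matroids}
We use the terminology of \cite{BB,JL}. Fix a tract $F$ with nullset $N_F$, and let $\epsilon\in F^\times$ be the element with $1+\epsilon\in N_F$. Let $\br=(r_1,\dots,r_s)$ with $0<r_1<\dots<r_s$, and put $r=r_s$. We allow $s=0$, in which case $r=0$.

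A \emph{Grassmann--Pl\"ucker flag} of rank $\br$ on a finite set $E$ is a tuple $\varphi=(\varphi_1,\dots,\varphi_s)$ of nonzero alternating functions $\varphi_i:E^{r_i}\to F$ such that
\begin{equation}\label{flag}
 \sum_{k=1}^{r_j+1}\epsilon^k\,\varphi_i(y_k,x_1,\dots,x_{r_i-1})\,\varphi_j(y_1,\dots,\widehat{y_k},\dots,y_{r_j+1})\ \in\ N_F
\end{equation}
for all $i\leq j$ and all entries in $E$. The group $G=(F^\times)^s$ acts freely by scaling, and a \emph{flag $F$-matroid} $\bM=(M_1,\dots,M_s)$ is an orbit. For $E=[n]$, we write $\GP_\br(n)$ for the set of Grassmann--Pl\"ucker flags and $\Fl_\br(n)=\Fl(\br,n)(F)$ for the set of orbits. For $s=0$, both sets are a point.

We need three facts from \cite{JL}.
\begin{enumerate}
\item[(F1)] The underlying matroids of $\bM$ form a flag matroid \cite[Props.\ 2.3, 2.8]{JL}. In particular, a set that spans $M_s$ spans every $M_i$, and a loop of $M_s$ is a loop of every $M_i$.
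\item[(F2)] If $F$ is perfect, then the relations \eqref{flag} with $j\in\{i,i+1\}$ imply all the others, and every covector of $M_i$ is a covector of $M_{i+1}$ \cite[Thm.\ 2.17]{JL}.
\item[(F3)] Let $F$ be perfect, let $(\mu,\nu)$ be a Grassmann--Pl\"ucker flag of rank $(r,r+1)$ on $E$, and let $p\notin E$. Let $\widehat\nu$ be the alternating function on $E\cup\{p\}$ that extends $\nu$ and satisfies
\[
 \widehat\nu(x_1,\dots,x_r,p)=\mu(x_1,\dots,x_r)\qquad\text{for }x_1,\dots,x_r\in E.
\]
Then $\widehat\nu$ is a Grassmann--Pl\"ucker function \cite[Prop.\ 2.25 and its proof]{JL}.
\end{enumerate}
Fact (F3) also holds for $r=0$ and $\mu=1$, because every nonzero function of one variable is a Grassmann--Pl\"ucker function.

\subsection{The weak order}\label{weak}
We write $\varphi\leq\psi$ if $\varphi_i(x)\in\{0,\psi_i(x)\}$ for all $i$ and $x$. We write $\bM\leq\bM'$ if this holds for some representatives. In that case, each representative of one flag is comparable with exactly one representative of the other, because the functions are nonzero. It follows that $\leq$ is a partial order on $\Fl_\br(n)$ and that
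\[
 \GP_\br(n)\longrightarrow\Fl_\br(n)
\]
is a principal $G$-covering. This holds both for the order complexes and for the topologies given by upper sets.

\subsection{Pullbacks}
Let $f$ be a partially defined map from $E'$ to $E$. We define $f^*\varphi_i(x_1,\dots,x_{r_i})$ to be $\varphi_i(fx_1,\dots,fx_{r_i})$ if all the $fx_k$ are defined, and $0$ otherwise. We write $f\subseteq g$ if $g$ extends $f$.

\begin{lemma}\label{pullback}
If the image of $f$ spans $M_s$, then $f^*\bM$ is a flag $F$-matroid of rank $\br$ on $E'$. If moreover $f\subseteq g$ and $\bM\leq\bM'$, then $f^*\bM\leq g^*\bM'$.
\end{lemma}

\begin{proof}
The functions $f^*\varphi_i$ are alternating, and they are nonzero by (F1). Consider a relation \eqref{flag} for $f^*\varphi$. If $f$ is defined on all its entries, then it is a relation for $\varphi$. Otherwise every term vanishes, since each entry occurs in one of the two factors of each term. The second claim is immediate from the definitions.
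\end{proof}

In particular, adding a loop embeds $\GP_\br(n)$ in $\GP_\br(n+1)$ and $\Fl_\br(n)$ in $\Fl_\br(n+1)$. The unions are $\GP_\br(\infty)$ and $\Fl_\br(\infty)$.

\subsection{Topology of posets}
A map is \emph{$k$-connected} if it is bijective on $\pi_i$ for $i<k$ and surjective on $\pi_k$. We use the following standard facts.
\begin{enumerate}
\item[(P1)] Order-preserving maps $a\leq b$ are homotopic, by a homotopy that is stationary at each element where they agree \cite{Quillen}.
\item[(P2)] Let $q:Q\to P$ be order-preserving. If every fibre $q^{-1}(P_{\leq x})$ is contractible, then $q$ is a homotopy equivalence \cite{Quillen}. If every fibre is $(k-1)$-connected, then $q$ is $k$-connected. Both statements follow by writing $\|Q\|$ as the homotopy colimit of the fibres over $P$.
\item[(P3)] There is a natural weak equivalence from $\|P\|$ to $P$, topologized by upper sets \cite{McCord}.
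\item[(P4)] The complex of independent sets of a matroid of rank $m\geq1$ is $(m-2)$-connected \cite{Bjorner92}.
\end{enumerate}

\section{Flags on an infinite ground set}

In this section, $F$ is perfect and $\br^+=(r_1,\dots,r_s,r+1)$. The argument is a matroid version of the usual proof that the infinite Stiefel manifold is contractible. We use a fresh element of the ground set to record the kernel of the last step of the flag.

\begin{prop}\label{forget}
The map $\pi:\GP_{\br^+}(\infty)\to\GP_\br(\infty)$ that forgets the last function is a homotopy equivalence.
\end{prop}

\begin{proof}
Fix $\psi\in\GP_\br(\infty)$ and let
\[
 \Phi=\big\{(\varphi,\nu)\in\GP_{\br^+}(\infty)\ \big|\ \varphi\leq\psi\big\}.
\]
By (P2), it suffices to show that $\Phi$ is contractible. Let $A\subset\Phi$ be a finite subposet. Choose $n$ such that $\psi$ and all members of $A$ are supported on $[n]$, and put $p=n+1$.

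\medskip\noindent\textbf{Two extensions.}
Let $\varphi\leq\psi$. Put $\mu=\varphi_s$, or $\mu=1$ if $s=0$, and regard $p$ as a loop of $\varphi$. Let $\mu^p$ be the alternating function on $[n+1]$ that vanishes on $[n]^{r+1}$ and satisfies $\mu^p(x,p)=\mu(x)$. It is a Grassmann--Pl\"ucker function, since adding a coloop is dual to adding a loop. For $(\varphi,\nu)\in A$, let $\widehat\nu$ be the Grassmann--Pl\"ucker function from (F3).

Let $\lambda$ be either $\mu^p$ or $\widehat\nu$. Then
\[
 \lambda(z_1,\dots,z_r,p)=\mu(z_1,\dots,z_r)\qquad\text{for all }z_1,\dots,z_r\in[n+1],
\]
where both sides vanish if some $z_k$ equals $p$. If $s>0$, the relation \eqref{flag} for the pair $(\mu,\lambda)$ with entries $x_1,\dots,x_{r-1}$ is therefore the Pl\"ucker relation for $\lambda$ with entries $x_1,\dots,x_{r-1},p$. By (F2), $(\varphi,\lambda)$ is a Grassmann--Pl\"ucker flag of rank $\br^+$, and so it lies in $\Phi$. In particular, $(\psi,\psi_s^p)\in\Phi$, where we read $\psi_s=1$ if $s=0$. Hence $\Phi$ is nonempty.

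\medskip\noindent\textbf{The contraction.}
Up to fixed signs, each value of $\widehat\nu$ is a value of $\nu$, a value of $\mu$, or $0$. Thus $\widehat\nu$ and $\mu^p$ depend on $(\varphi,\nu)$ in an order-preserving way. We obtain a zigzag of order-preserving maps $A\to\Phi$,
\[
 (\varphi,\nu)\ \leq\ (\varphi,\widehat\nu)\ \geq\ (\varphi,\mu^p)\ \leq\ (\psi,\psi_s^p).
\]
The first map is the inclusion and the last is constant. By (P1), $\|A\|$ is null-homotopic in $\|\Phi\|$. Every compact subset of $\|\Phi\|$ lies in such an $\|A\|$, so $\Phi$ is contractible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
The group $G\times F^\times$ acts freely on $X=\|\GP_{\br^+}(\infty)\|$. Classifying the $F^\times$-covering $X/G\to X/(G\times F^\times)$ gives a map $c:X\to EF^\times$ that is $G$-invariant and $F^\times$-equivariant. The map
\[
 (\pi,c):\ X\longrightarrow\|\GP_\br(\infty)\|\times EF^\times
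\]
is equivariant for $G\times F^\times$, and it is a homotopy equivalence by Proposition \ref{forget}. Both sides are principal coverings of their quotients. Passing to the quotients proves the first claim.

Starting from $s=0$, Proposition \ref{forget} shows by induction that $\GP_{(1,\dots,r)}(\infty)$ is contractible. This proves the second claim.
\end{proof}

\section{Stability}

In this section, $F$ is an arbitrary tract. As in the classical stability arguments for linear groups, we map a highly connected complex of auxiliary data to the space in question. Here the data are sets of elements that can be deleted, and the labels that they free up are used to hold copies of the last element.

\begin{proof}[Proof of Theorem \ref{C}]
Let $E=[n+1]$, $z=n+1$ and $P=\Fl_\br(n+1)$. Let $\iota:P_0\to P$ be the inclusion of $P_0=\Fl_\br(n)$. By (F1), $P_0$ consists of the flags in whose top constituent $z$ is a loop.

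Let $Q$ be the set of triples $(\bM,S,T)$ such that $\bM\in P$, $\emptyset\neq S\subseteq T\subseteq E$, and $E-T$ spans $M_s$. We order $Q$ by
\[
 (\bM,S,T)\leq(\bM',S',T')\quad\Longleftrightarrow\quad \bM\leq\bM'\ \text{ and }\ S\subseteq S'\subseteq T'\subseteq T.
\]
Let $q:Q\to P$ be the projection.

\medskip\noindent\textbf{Step 1: $q$ is $(n-r)$-connected.}
Fix $\bM\in P$. A set that spans a weak image of $M_s$ also spans $M_s$. So $(\bM',S,T)\mapsto(\bM,S,T)$ is an order-preserving retraction of $q^{-1}(P_{\leq\bM})$ onto $q^{-1}(\bM)$, and it lies above the identity. By (P1), the two posets are homotopy equivalent.

The poset $q^{-1}(\bM)$ consists of the intervals $[S,T]$ in the poset of nonempty coindependent sets of $M_s$. By \cite{Walker}, its order complex is homeomorphic to the complex of coindependent sets. The dual of $M_s$ has rank $n+1-r$, so this complex is $(n-r-1)$-connected by (P4). Now apply (P2).

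\medskip\noindent\textbf{Step 2: $q$ factors through $P_0$ up to homotopy.}
Given $S$ and $T$, we define three partial maps from $E$ to itself:
\begin{itemize}
\item $f$ is the identity on $E-T$;
\item $g$ extends $f$ by sending all of $S$ to $z$;
\item $h$ is the restriction of $g$ to $E-\{z\}$.
\end{itemize}
The images of $f$ and $g$ contain $E-T$. So does the image of $h$. This is clear if $z\in T$. If $z\notin T$, then $S$ is a nonempty subset of $E-\{z\}$, which $h$ sends to $z$.

When a triple increases in $Q$, each of $f$, $g$ and $h$ is replaced by an extension of itself. Moreover, $\mathrm{id}\supseteq f\subseteq g\supseteq h$. By Lemma \ref{pullback}, we get a zigzag of order-preserving maps $Q\to P$,
\begin{equation}\label{zigzag}
 \bM\ \geq\ f^*\bM\ \leq\ g^*\bM\ \geq\ h^*\bM.
\end{equation}
Since $z$ is a loop of $h^*\bM$, the last map is of the form $\iota\rho$ with $\rho:Q\to P_0$.

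\medskip\noindent\textbf{Step 3: conclusion.}
Define $j:P_0\to Q$ by $j(\bM)=(\bM,\{z\},\{z\})$. All four maps in \eqref{zigzag} send $j(\bM)$ to $\bM$. By (P1), on homotopy groups based at an element of $P_0$ we have
\[
 q_*=\iota_*\rho_*,\qquad \rho_*j_*=\mathrm{id},\qquad \iota_*=q_*j_*.
\]
The same equations hold on $\pi_0$. The first shows that $\iota_*$ is surjective whenever $q_*$ is. The other two show that $\iota_*$ is injective whenever $q_*$ is. The theorem follows from Step 1.
\end{proof}

\section{Oriented flag varieties}

Let $F=\S$. The sign of a nonzero real number is unchanged by a small perturbation, so all sign maps below are continuous for the topologies given by upper sets. We use (P3) to pass between these topologies and order complexes.

\subsection{Complete flags}

\begin{proof}[Proof of Theorem \ref{A}]
Let $\br=(1,\dots,r)$ and $G=\{\pm1\}^r$. By Proposition \ref{forget}, $\GP_\br(\infty)$ is contractible. By Theorem \ref{C}, the inclusion $\Fl_\br(n)\to\Fl_\br(\infty)$ is $(n-r)$-connected. Hence the restricted $G$-covering $\GP_\br(n)$ is $(n-r-1)$-connected.

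The Stiefel manifold of orthonormal $r$-frames in $\R^n$ is also $(n-r-1)$-connected, and it is a principal $G$-covering of $\Fl(\br,n)(\R)$. The map
\[
 (v_1,\dots,v_r)\longmapsto\big(\sign(v_1\wedge\dots\wedge v_i)\big)_{i=1,\dots,r}
\]
from the Stiefel manifold to $\GP_\br(n)$ lifts the sign map. It is equivariant with respect to the automorphism $(a_i)_i\mapsto(a_1\cdots a_i)_i$ of $G$.

Both base spaces are therefore connected. If $n-r\geq2$, both have fundamental group $G$, and the sign map induces the above automorphism on it. Both have $\pi_i=0$ for $2\leq i<n-r$. This proves the first claim. The second follows by passing to the limit, and the last is Theorem \ref{B}.
\end{proof}

\subsection{Characteristic classes}
We use the spherical quasifibration theorem of Anderson and Davis \cite{AD}. It concerns an order-preserving map $b\mapsto M(b)$ from a poset $B$ to $\MacP(k,n)$. Let $\Sigma$ be the set of pairs $(b,X)$ in which $X$ is a nonzero covector of $M(b)$, ordered componentwise. The theorem states that $\|\Sigma\|\to\|B\|$ is a quasifibration whose fibres are the covector spheres $S^{k-1}$.

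\begin{proof}[Proof of Theorem \ref{D}]
All cohomology has coefficients in $\F_2$. We may assume that $r_s<n$, since a constituent of rank $n$ is unique. Let $B=\Fl_\br(n)$, $r_0=0$ and $r_{s+1}=n$, and let $M_{s+1}$ be the free oriented matroid on $[n]$. The constituents give sphere quasifibrations $\Sigma_i\to B$, and (F2) gives inclusions
\[
 \Sigma_1\subset\dots\subset\Sigma_{s+1}.
\]
The group $C=\{\pm1\}$ acts freely on all of them by negating $X$.

The Borel construction $(\Sigma_i)_{hC}\to B\times BC$ has homotopy fibre $S^{r_i-1}$. Let
\[
 e_i\in H^*(B\times BC)=H^*(B)[t]
\]
be its Euler class, which is homogeneous of degree $r_i$. By the Gysin sequence, $e_i$ generates the kernel of $H^*(B)[t]\to H^*((\Sigma_i)_{hC})$. Over a point of $B$, this kernel is nonzero, because $C$ acts freely on a finite complex. Hence $e_i$ is monic of degree $r_i$ in $t$. Since $\Sigma_{s+1}$ is the product of $B$ with the antipodal sphere $S^{n-1}$, we have $e_{s+1}=t^n$.

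The inclusion $\Sigma_{i-1}\subset\Sigma_i$ shows that $e_{i-1}$ divides $e_i$. Put $e_0=1$ and $u_i=e_i/e_{i-1}$. Then $u_i$ is monic and homogeneous of degree $g_i=r_i-r_{i-1}$, and
\[
 u_1\cdots u_{s+1}=t^n.
\]

Let $0=V_0\subset\dots\subset V_{s+1}=\R^n$ be the tautological flag on $\Fl(\br,n)(\R)$. By Borel's theorem \cite{Borel}, the cohomology ring of this manifold is generated by the Stiefel--Whitney classes $w_k(V_i/V_{i-1})$ with $1\leq k\leq g_i$. The defining relations are the coefficients of the equation
\[
 \prod_{i=1}^{s+1}\Big(\sum_{k=0}^{g_i}w_k(V_i/V_{i-1})\,t^{g_i-k}\Big)=t^n.
\]
So there is a homomorphism $\theta$ of graded rings that sends $w_k(V_i/V_{i-1})$ to the coefficient of $t^{g_i-k}$ in $u_i$.

Taking signs defines a $C$-equivariant map from the sphere bundle of $V_i$ to $\Sigma_i$ that covers the sign map. Therefore $\sign^*e_i$ is divisible by the Euler class $\sum_kw_k(V_i)\,t^{r_i-k}$ of the Borel construction of that sphere bundle. Both polynomials are monic of degree $r_i$, so they are equal. The Whitney sum formula now gives $\sign^*\circ\,\theta=\mathrm{id}$.
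\end{proof}

\section{The combinatorial flag variety}

\subsection{Higgs lifts}
We write $\rho_M$ for the rank function of a matroid $M$ on $[n]$ and recall the following from \cite{Higgs,Kung}. A matroid $M$ is a quotient of $N$ if and only if $\rho_N-\rho_M$ is non-decreasing on subsets. Quotients of equal rank coincide. If $M$ is a proper quotient of $N$, then
\[
 \min(\rho_M+1,\ \rho_N)
\]
is the rank function of a matroid $H(M,N)$, the \emph{Higgs lift} of $M$ towards $N$. Its rank exceeds that of $M$ by one, and it lies between $M$ and $N$ in the quotient order.

Consequently, $\Omega_n$ is pure of dimension $n-2$. Its chambers correspond to the flag matroids $c=(M_0,\dots,M_n)$ of rank $(0,\dots,n)$. For such a chamber, we write $\rho_i=\rho_{M_i}$ and define
\[
 D(c)=\big\{i\in[n-1]\ \big|\ M_i\neq H(M_{i-1},M_{i+1})\big\},\qquad
 \omega(c)=\sum_{i=0}^n\ \sum_{A\subseteq[n]}\rho_i(A).
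\]
We call $\omega(c)$ the \emph{weight} of $c$. For $J\subseteq[n-1]$, let $c_J$ be the face $\{M_j\mid j\in J\}$.

\begin{lemma}\label{gate}
If $D(c)\subseteq J$, then every other chamber containing $c_J$ has smaller weight than $c$. If $D(c)\not\subseteq J$, then some chamber containing $c_J$ has larger weight than $c$.
\end{lemma}

\begin{proof}
The function $d_i=\rho_i-\rho_{i-1}$ is non-decreasing, with $d_i(\emptyset)=0$ and $d_i([n])=1$. So it takes values in $\{0,1\}$. The equation
\[
 \rho_i(A)=\min\big(\rho_{i-1}(A)+1,\ \rho_{i+1}(A)\big)
\]
fails exactly when $d_i(A)=0$ and $d_{i+1}(A)=1$. Thus $i\notin D(c)$ if and only if $d_i\geq d_{i+1}$.

Let $a<b$ be consecutive elements of $J\cup\{0,n\}$. Every chamber containing $c_J$ satisfies
\[
 \rho_i\ \leq\ \min(\rho_a+i-a,\ \rho_b)\qquad\text{for }a<i<b.
\]
If $D(c)\subseteq J$, then $d_{a+1}\geq\dots\geq d_b$ for the chamber $c$, so $c$ attains all these bounds. This proves the first claim.

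If $i\in D(c)-J$, replace $M_i$ by $H(M_{i-1},M_{i+1})$. The new chamber contains $c_J$ and has larger weight.
\end{proof}

\subsection{The shelling}
The following argument is modelled on Bj\"orner's shelling of Tits buildings \cite{Bjorner84}. The flag of uniform matroids plays the role of the base chamber.

\begin{proof}[Proof of Theorem \ref{E}]
List the chambers in any order of non-increasing weight. By Lemma \ref{gate}, the faces of $c$ that lie in no earlier chamber are exactly those containing $c_{D(c)}$. This says that the order is a shelling with restriction map $c\mapsto c_{D(c)}$.

A pure shellable complex is Cohen--Macaulay. It is homotopy equivalent to a wedge of top-dimensional spheres, one for each chamber that equals its own restriction \cite{Bjorner92}. Here these are the chambers with $D(c)=[n-1]$.
\end{proof}

\begin{rem}
The shelling also counts the points of flag varieties over the Krasner hyperfield. The flag matroids on $[n]$ whose set of ranks is $J\subseteq[n-1]$ are in bijection with the chambers $c$ that satisfy $D(c)\subseteq J$. For example, $\Omega_3$ is a connected graph with $14$ vertices and $22$ edges, and so it is a wedge of $9$ circles up to homotopy.
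\end{rem}

\end{document}
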